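\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{klem}[thm]{Key Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\B}{{\mathbb B}^n}
\newcommand{\Q}{\mathbb Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\dd}{i\partial\bar\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title[Negative curvature and the K\"ahler--Einstein metric]{Negative sectional curvature and the \\ K\"ahler--Einstein metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every complex dimension $n\ge 2$ we construct compact K\"ahler manifolds of negative sectional curvature by dividing ball quotients by complex reflections. Their K\"ahler--Einstein metrics have positive sectional curvature somewhere, and positive holomorphic sectional curvature somewhere if $n\ge3$.

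In particular, the K\"ahler--Ricci flow on a compact manifold can lose negative curvature permanently.

The same construction gives simply-connected K\"ahler manifolds with cocompact discrete isometry groups which are arbitrarily close to being quarter-pinched, but are not biholomorphic to the ball.
\end{abstract}
\maketitle

\section{Introduction}
Which complex manifolds carry a K\"ahler metric of negative sectional curvature? Seshadri \cite{ses} found an obstruction that lies in the complex structure alone: a product has no complete K\"ahler metric with curvature between two negative constants (see also \cite{sz}). There is a natural candidate for a general criterion. A manifold with such a metric has a complete K\"ahler--Einstein metric, unique up to scale, by Aubin \cite{aub} and Yau \cite{yau} in the compact case and by Wu and Yau \cite{wy} in general. This metric depends only on the complex structure, and one may hope that it is negatively curved whenever some K\"ahler metric is. We show that this fails for compact manifolds in every dimension $n\ge2$.

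\begin{thm}\label{mai}
Let $n\ge2$ and $\Lambda>1$. There is a compact complex manifold $X$ of dimension $n$ with the following properties.
\begin{enumerate}
\item[(i)] The class $2\pi c_1(K_X)$ contains a K\"ahler metric of negative sectional curvature. Its curvature is even very strongly negative in the sense of Siu.
\item[(ii)] For every K\"ahler metric on $X$ with nonpositive sectional curvature, there are unit vectors $x,y$ at some point such that $\Ric(x,x)<\Lambda\Ric(y,y)$.
\item[(iii)] The K\"ahler--Einstein metric of $X$ has positive sectional curvature somewhere. If $n\ge3$, it has positive holomorphic sectional curvature somewhere.
\end{enumerate}
\end{thm}

Few constructions of compact negatively curved K\"ahler manifolds are known. Apart from ball quotients, there are those of Mostow and Siu \cite{ms}, Zheng \cite{zhe}, Deraux \cite{der}, and Stover and Toledo \cite{st}. They come from complex hyperbolic metrics with cone angles {\it larger} than $2\pi$. Guenancia and Hamenst\"adt \cite{gh} proved that suitable Stover--Toledo manifolds do have negatively curved K\"ahler--Einstein metrics. Our manifolds have a cone angle {\it smaller} than $2\pi$: they have a ball quotient as a branched cover. For an earlier obstruction, due to Cheung, to negative holomorphic sectional curvature of K\"ahler--Einstein surfaces, see \cite{bg}. The noncompact local models that we use belong to the class of disc bundles, whose curvature is studied in \cite{bla}, \cite{hcw} and \cite{hcwz}.

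\begin{cor}\label{flow}
Let $X$ be as in Theorem \ref{mai}.
\begin{enumerate}
\item[(a)] No compact K\"ahler--Einstein manifold of nonpositive sectional curvature is homotopy equivalent to $X$.
\item[(b)] The normalized K\"ahler--Ricci flow starting from the metric in {\rm (i)} has positive sectional curvature somewhere at all large times. If $n\ge3$, the same holds for holomorphic sectional curvature.
\end{enumerate}
\end{cor}

The construction also bears on pinching. By Hern\'andez \cite{her} and Yau and Zheng \cite{yz}, a compact K\"ahler manifold of dimension at least two with sectional curvature $-4\le K\le-1$ is a ball quotient. Deraux and Seshadri \cite{ds} showed that nearly this pinching forces the ratios of Chern numbers to be nearly those of a ball quotient. It is then natural to ask whether the universal cover must be the ball, or whether there are K\"ahler analogues of the examples of Gromov and Thurston \cite{gt}. (Minemyer \cite{min} found almost quarter-pinched metrics on Stover--Toledo manifolds, but those metrics are not K\"ahler.)

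\begin{thm}\label{pin}
Let $0<\varepsilon<1$. For every $n\ge2$ there is a complete simply-connected K\"ahler manifold $M$ of dimension $n$, with a discrete cocompact group of holomorphic isometries, such that
$$-4-\varepsilon\le K\le-1+\varepsilon$$
and $M$ is not biholomorphic to $\B$. If $n$ exceeds a constant depending only on $\varepsilon$, the complete K\"ahler--Einstein metric of $M$ has positive holomorphic sectional curvature somewhere.
\end{thm}

{\bf Remark:} The groups in Theorem \ref{pin} contain torsion, so the compact quotients are orbifolds. I do not know whether they are finitely covered by manifolds. I also do not settle two questions recorded in \cite{ses}. One is whether a product can have a complete K\"ahler metric with $K\le-1$. The other is whether the universal cover of a compact negatively curved K\"ahler manifold is a bounded domain. (Without a compact quotient, a counterexample is given in \cite{oai}.) The manifolds of Theorem \ref{mai} are new test cases for the second question. \vspace{2mm}

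Here is an outline of the proof. We find a lattice $\Gamma$ acting on $\B$ whose only torsion elements are complex reflections of order $m$, with mirrors far apart. Then $X=\B/\Gamma$ is smooth, and its complex hyperbolic metric has cone angle $2\pi/m$ along a divisor. This cone carries positive curvature, but a wide tube has enough negative curvature to absorb it. On the other hand, passing to the quotient multiplies the degree of the normal bundle of the divisor by $m$. The Gauss--Codazzi equations then show that the normal bundle is too negative for an Einstein metric of nonpositive curvature. Changing a cone angle inside a wide tube is the idea of \cite{gt}. We implement it by Calabi's ansatz \cite{cal}, in the momentum coordinate of \cite{hs}.

\section{Proof}
For a K\"ahler form $\omega=\dd\Psi$ we put $g_{\alpha\bar\beta}=\Psi_{\alpha\bar\beta}$ and
\begin{equation}\label{def}
R_{\alpha\bar\beta\gamma\bar\delta}=-\Psi_{\alpha\bar\beta\gamma\bar\delta}+g^{p\bar q}\,\Psi_{\alpha\gamma\bar q}\Psi_{p\bar\beta\bar\delta}.
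\end{equation}
For a Hermitian matrix $\xi$, let $R(\xi)=R_{\alpha\bar\beta\gamma\bar\delta}\,\xi^{\alpha\bar\beta}\xi^{\gamma\bar\delta}$. We give a real vector $V+\bar V$, with $V$ of type $(1,0)$, the squared length $g(V,\bar V)$. The plane with orthonormal basis $V_1+\bar V_1$, $V_2+\bar V_2$ then has sectional curvature
\begin{equation}\label{sec}
K=\tfrac12R(\xi),\qquad \xi=i(V_1\otimes\bar V_2-V_2\otimes\bar V_1)\ne0.
\end{equation}
The curvature is {\it very strongly negative} \cite{siu} if $R(\xi)<0$ for all Hermitian $\xi\neq0$. This implies $K<0$.

Write the points of $\B$ as $(z,w)\in{\mathbb C}^{n-1}\times{\mathbb C}$. The complex hyperbolic metric $\omega_0=-\dd\log(1-|z|^2-|w|^2)$ has $-4\le K\le-1$. Let $H=\{w=0\}$ and
$$h=-\log(1-|z|^2),\qquad t=\log|w|^2+h.$$
Then $e^t=\tanh^2d(\cdot,H)$, so every automorphism of $\B$ that preserves $H$ preserves $t$. Also $\omega_0=\dd(h+U_0(t))$, where $U_0(t)=-\log(1-e^t)$.

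\begin{defn}
Let $\mu,\tau_0>0$. A {\it profile of slope $\mu$} is a smooth function $\varphi$ on $[\tau_0,\infty)$, positive on $(\tau_0,\infty)$, such that
$$\varphi(\tau_0)=0,\qquad\varphi'(\tau_0)=\mu,\qquad\varphi(\tau)=\tau(\tau-1)\ \text{ for large }\tau.$$
\end{defn}

Given a profile, the equation $t=-\int_\tau^\infty d\sigma/\varphi(\sigma)$ defines $\tau\in(\tau_0,\infty)$ as a function of $t\in(-\infty,0)$, with $d\tau/dt=\varphi$. For $t$ near $0$ we have $\tau=(1-e^t)^{-1}=1+U_0'(t)$. Let $U$ be the function with $1+U'(t)=\tau$ which equals $U_0$ near $t=0$. On $\B\setminus H$ define
\begin{equation}\label{ans}
\omega_\varphi=\dd\big(h+U(t)\big)=\tau\,\dd h+\varphi\; i\partial t\wedge\bar\partial t.
\end{equation}
This is a K\"ahler form. It equals $\omega_0+\dd(U-U_0)(t)$, so it is invariant under the stabilizer of $H$ and agrees with $\omega_0$ beyond a finite distance from $H$.

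\begin{lem}\label{mod}
Let $\varphi$ be a profile of slope $\mu$.
\begin{enumerate}
\item[(a)] In the coordinates $(z,W)$, where $W$ is any branch of $w^\mu$, the form $\omega_\varphi$ extends to a smooth K\"ahler form on $\Omega=\{|z|^2+|W|^{2/\mu}<1\}$, invariant under rotations of $W$.
\item[(b)] Put $a=(\tau+\varphi)/\tau^2$, $b=(\varphi/\tau)'$ and $c=\varphi''$. At each point of $\Omega$ there is a unitary frame in which
\begin{equation}\label{quad}
-R(\xi)=a\big((\tr A)^2+\tr A^2\big)+2b\big(s\tr A+|u|^2\big)+cs^2
\end{equation}
for every Hermitian $\xi=\left(\begin{smallmatrix}A&u\\ u^*&s\end{smallmatrix}\right)$, where $A$ has size $n-1$.
\item[(c)] If $\tau_0=(n+\mu)/(n+1)$, the Ricci form satisfies $\Ric(\omega_\varphi)+(n+1)\omega_\varphi=-\dd\psi$. Here $\psi$ is smooth on $\Omega$, depends only on $t$, and vanishes for $t$ near $0$.
\end{enumerate}
\end{lem}

\begin{proof}
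(a) Let $\rho=e^{\mu t}=|W|^2e^{\mu h}$, a smooth function on $\Omega$. The difference $1/\varphi-1/(\mu(\tau-\tau_0))$ is smooth up to $\tau_0$. Hence $\rho$ is $\tau-\tau_0$ times a smooth positive function of $\tau$, and $\tau\mapsto\rho$ is a diffeomorphism from $[\tau_0,\infty)$ to $[0,1)$. Write $U=(\tau_0-1)t+f(\rho)$. Then $f'(\rho)=(\tau-\tau_0)/(\mu\rho)$ is smooth and positive on $[0,1)$. Since $\log|w|^2$ is pluriharmonic,
$$\omega_\varphi=\dd\big(\tau_0h+f(|W|^2e^{\mu h})\big).$$
This form is smooth on $\Omega$. Along $W=0$ it is $\tau_0\,\dd h+f'(0)e^{\mu h}\,i\,dW\wedge d\bar W$, which is positive.

(b) By continuity and the compactness of the unitary group, we may assume $W\ne0$. By invariance we may assume $z=0$. Use $\log w$ as the $n$-th coordinate. Since $h=|z|^2+\frac12|z|^4+O(|z|^6)$, the potential in (\ref{ans}) is
$$\Psi=U+\tau|z|^2+\tfrac12(\tau+\varphi)|z|^4+O(|z|^6),$$
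where $U$, $\tau$ and $\varphi$ are evaluated at $t=\log|w|^2$. On these coefficients, both $\partial_n$ and $\partial_{\bar n}$ act as $\varphi\,d/d\tau$. Let $i,j,k,l<n$. At $z=0$ the metric is diagonal, with $g_{i\bar j}=\tau\delta_{ij}$ and $g_{n\bar n}=\varphi$. The only nonzero derivatives $\Psi_{\alpha\gamma\bar q}$ are $\Psi_{nn\bar n}=\varphi\varphi'$ and $\Psi_{ni\bar j}=\Psi_{in\bar j}=\varphi\delta_{ij}$. Thus (\ref{def}) gives
\begin{align*}
R_{i\bar jk\bar l}&=-(\tau+\varphi)(\delta_{ij}\delta_{kl}+\delta_{il}\delta_{kj}),\\
R_{i\bar jn\bar n}&=-(\varphi\varphi'-\varphi^2/\tau)\,\delta_{ij},\\
R_{n\bar nn\bar n}&=-\varphi(\varphi\varphi')'+\varphi(\varphi')^2=-\varphi^2\varphi''.
\end{align*}
All components not obtained from these by the K\"ahler symmetries vanish. Rescaling the frame to unit length turns the three coefficients into $-a$, $-b$ and $-c$. This proves (\ref{quad}).

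(c) By (\ref{ans}), in the coordinates $(z,\log w)$ we have $\det g=\tau^{n-1}\varphi\,e^{nh}$. As $\dd h=\dd t$, the stated equation holds on $W\ne0$ with
$$\psi=(n-1)\log\tau+\log\varphi-t-(n+1)U.$$
Near $t=0$ we have $\varphi=\tau^2e^t$ and $U=\log\tau$, so $\psi=0$. Up to a smooth function of $\rho\in[0,1)$, $\psi$ equals $\big(\mu-1-(n+1)(\tau_0-1)\big)t$. This coefficient is zero by the choice of $\tau_0$.
\end{proof}

\begin{klem}\label{key}
Let $m\ge2$ be an integer and $\tau_0=(n+m)/(n+1)$. There is a profile $\varphi$ of slope $m$ on $[\tau_0,\infty)$ for which $\omega_\varphi$ has very strongly negative curvature on $\Omega$.
\end{klem}

\begin{proof}
Suppose that $a>0$, $b>0$ and $ac\ge b^2$. Then (\ref{quad}) gives
$$-R(\xi)\ge a\tr A^2+2b|u|^2+\frac1a\,(a\tr A+bs)^2,$$
and the right side is positive unless $\xi=0$. So it is enough to arrange these three inequalities.

The substitution $\varphi=\tau(e^v-1)$ makes them linear. Indeed,
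$$a=\frac{e^v}{\tau},\qquad b=e^vv',\qquad c=e^v\big(2v'+\tau v''+\tau(v')^2\big),$$
and hence
$$ac-b^2=\frac{e^{2v}}{\tau^2}\,(\tau^2v')'.$$
Now $\tau^2v'$ is the derivative of $v$ with respect to $x=-1/\tau$. We therefore need $v$ to be a convex function of $x$ with positive derivative. For $\varphi$ to be a profile of slope $m$, we also need $v(\tau_0)=0$, $\tau_0v'(\tau_0)=m$, and $v=\log\tau$ for large $\tau$.

Consider
$$v_1=m(1-\tau_0/\tau)=m(1+\tau_0x),\qquad v_2=\log\tau=-\log(-x).$$
Both are convex in $x$ with positive derivative, and $v_1$ satisfies the conditions at $\tau_0$. We have
$$m\tau_0\le m(m+2)/3<e^{m-1}.$$
The last inequality reads $8/3<e$ for $m=2$, and follows by induction for larger $m$. Thus $v_1>v_2$ at $\tau=m\tau_0$, while $v_2-v_1\to\infty$ as $\tau\to\infty$.

Choose a smooth convex function $\theta$ on $\mathbb R$ with $\theta(y)=\max(y,0)$ outside a small interval about $0$. Then $0\le\theta'\le1$. Set $v=v_1$ for $\tau\le m\tau_0$, and $v=v_1+\theta(v_2-v_1)$ for $\tau\ge m\tau_0$. If the interval is small enough, the two formulas agree near $m\tau_0$. With dots denoting derivatives in $x$, the second formula gives
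$$\dot v=(1-\theta')\dot v_1+\theta'\dot v_2>0,\qquad\ddot v=\theta'\ddot v_2+\theta''(\dot v_2-\dot v_1)^2\ge0.$$
Finally, $v=v_2$ for large $\tau$.
\end{proof}

Next we need a compact quotient with room for this metric. A {\it complex reflection} is an element $1+(\lambda-1)\Pi$ of $U(n,1)$, where $\lambda\ne1$ and $\Pi$ is the orthogonal projection onto a positive line. Its fixed set in $\B$ is called its {\it mirror}. In suitable coordinates it is the map $(z,w)\mapsto(z,\lambda w)$, with mirror $H$.

\begin{lem}\label{lat}
Let $n\ge2$, let $m$ be a prime and let $L>0$. There is a cocompact lattice $\Gamma\subset U(n,1)$ with torsion, such that every nontrivial element of finite order is a complex reflection of order $m$, and distinct mirrors are at distance greater than $L$.
\end{lem}

\begin{proof}
Let $E=\Q(e^{2\pi i/8m})$ and $F=E\cap\mathbb R$. Then $F\neq\Q$ is totally real and $E=F(i)$. Choose $\alpha\in\OO_F$ which is positive and whose images under all the other embeddings of $F$ are negative. The Hermitian form
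$$\langle x,y\rangle=-\alpha x_0\bar y_0+x_1\bar y_1+\dots+x_n\bar y_n$$
has signature $(n,1)$, and is positive definite at the other real places of $F$. Its isometries in $GL_{n+1}(\OO_E)$ therefore form a cocompact lattice in $U(n,1)$ \cite{bhc}. Let $N=2m\,|N_{F/\Q}(\alpha)|$, let $q$ be a large power of $N$, and let $\Gamma(q)$ be the normal subgroup of matrices congruent to $1$ modulo $q$. Put
$$r=\mathrm{diag}(1,\dots,1,e^{2\pi i/m}),\qquad\Gamma=\Gamma(q)\langle r\rangle.$$
Let $\Pi_0$ be the projection onto the last basis vector $e_n$.

Suppose that $\gamma\in\Gamma\setminus\{1\}$ has finite order, with $\gamma\equiv r^j$ modulo $q$. The coefficients of the characteristic polynomials of $\gamma$ and $r^j$ are congruent modulo $q$, and all their Galois conjugates have modulus at most $2^{n+1}$. A nonzero element of $q\OO_E$ has a conjugate of modulus at least $q$. So for $q>2^{n+2}$ the polynomials are equal. As $\gamma$ is unitary and diagonalizable,
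$$\gamma=1+(\lambda-1)\Pi,\qquad\lambda=e^{2\pi ij/m}\ne1,$$
where $\Pi$ is a self-adjoint projection of rank one. Since $\lambda-1$ divides $m$, the matrix $\Pi-\Pi_0=(\gamma-r^j)/(\lambda-1)$ has entries in $(q/m)\OO_E$. In particular, $\Pi$ is integral.

We must show that the image of $\Pi$ is a positive line, since otherwise $\gamma$ would have an isolated fixed point. Let $y=\Pi e_n$ and $\beta=\langle y,y\rangle=\langle\Pi e_n,e_n\rangle\in\OO_F$. Then $\beta\equiv1$ modulo $q/m$, so $\beta\neq0$. We compute the Hilbert symbol $(\beta,-1)$ at each place of $F$.

At a prime $\mathfrak p$ dividing $N$, we have $\beta\equiv1$ modulo $4\mathfrak p$. So $\beta$ is a local square and the symbol is $1$. At any other prime $\mathfrak p$, the completion of $\OO_E^{n+1}$ is a unimodular Hermitian lattice. Its image under $\Pi$ is an orthogonal summand of rank one, and so is generated by a vector whose square is a unit. Hence $\beta$ is a unit times a norm from $E\otimes_FF_{\mathfrak p}$. As $\mathfrak p$ is odd, the symbol is again $1$. At the real places other than the given one, $\beta$ is positive because the form is definite. By Hilbert reciprocity the symbol is also $1$ at the given real place. That is, $\beta>0$, and $\gamma$ is a complex reflection of order $m$.

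Now let $\Pi\ne\Pi'$ come from two such elements, and put
$$T=\tr(\Pi\Pi')=\frac{|\langle y,y'\rangle|^2}{\langle y,y\rangle\langle y',y'\rangle}\ge0.$$
Then $T-1\in(q/m)\OO_F$. By the strict Cauchy--Schwarz inequality, every other embedding of $F$ sends $T-1$ into $[-1,0)$. The norm of $T-1$ is thus a nonzero multiple of $q/m$, and its modulus is at most $|T-1|$. It follows that $T\ge1+q/m$. The two mirrors are therefore disjoint, and their distance $d$ satisfies $\cosh^2d=T$. This exceeds $\cosh^2L$ if $q$ is large.
\end{proof}

For such a lattice, the stabilizer of a point of $\B$ is either trivial or generated by one reflection of order $m$. Hence $X=\B/\Gamma$ is a compact complex manifold, with local coordinates $(z,W)=(z,w^m)$ along the image of a mirror.

Assume that $H$ is a mirror and let $D\subset X$ be its image. Since the mirrors are uniformly separated, $D$ is a smooth compact hypersurface covered by $H$. The hyperbolic metric $\dd h$ of $H$ descends to a K\"ahler form $\eta$ on $D$, with Ricci form $-n\eta$. The function $e^{mt}=|W|^2e^{mh}$ is invariant under the stabilizer of $H$, so $\|\partial_W\|^2=e^{mh}$ defines a Hermitian metric on the normal bundle $N_D$. Therefore
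\begin{equation}\label{chern}
2\pi c_1(T_D)=-n[\eta],\qquad2\pi c_1(N_D)=-\mu[\eta],
\end{equation}
with $\mu=m$.

Let $\omega$ be an arbitrary K\"ahler metric on $X$. At a point of $D$, take a unitary frame $e_1,\dots,e_n$ with $e_n$ normal to $D$, and put
$$P=-\sum_{i,j<n}R_{i\bar ij\bar j},\qquad Q=-\sum_{i<n}R_{i\bar in\bar n},\qquad S=-R_{n\bar nn\bar n}.$$
These are well-defined functions on $D$, and
\begin{equation}\label{ric}
-\sum_{i<n}\Ric_{i\bar i}=P+Q,\qquad-\Ric_{n\bar n}=Q+S.
\end{equation}

\begin{lem}\label{obs}
If {\rm (\ref{chern})} holds with $\mu>0$, then
$$\int_D(nQ-\mu P)\,\omega^{n-1}\ge0\qquad\text{and}\qquad\int_DQ\,\omega^{n-1}>0.$$
If moreover $\Ric(\omega)=-\omega$, then at some point of $D$
$$R_{n\bar nn\bar n}\ge\frac{(n-2)\mu-n}{n+\mu}.$$
\end{lem}

\begin{proof}
Let $\sigma$ be the second fundamental form of $D$. By the Gauss--Codazzi equations for a holomorphic subbundle and its quotient, the curvature forms of $\det T_D$ and $N_D$ have traces $-P-|\sigma|^2$ and $-Q+|\sigma|^2$ with respect to $\omega|_D$. Put $\kappa=(n-1)\int_D\eta\wedge\omega^{n-2}>0$. Then (\ref{chern}) gives
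$$\int_D(P+|\sigma|^2)\,\omega^{n-1}=n\kappa,\qquad\int_D(Q-|\sigma|^2)\,\omega^{n-1}=\mu\kappa.$$
Both integral inequalities follow.

In the Einstein case, (\ref{ric}) says that $P+Q=n-1$ and $Q+S=1$. At a point where $nQ\ge\mu P$ we get $Q\ge(n-1)\mu/(n+\mu)$. Since $R_{n\bar nn\bar n}=Q-1$, this is the last assertion.
\end{proof}

We also need a known pointwise inequality (cf.\ \cite{ms}).

\begin{lem}\label{cs}
If $\omega$ has $K\le0$, then $P,Q,S\ge0$ and $Q^2\le(n-1)PS$.
\end{lem}

\begin{proof}
Each $R_{\alpha\bar\alpha\beta\bar\beta}$ is a nonnegative combination of sectional curvatures. This gives $P,Q,S\ge0$ and $-\sum_{i<n}R_{i\bar ii\bar i}\le P$. For $i<n$ and $y>0$, take $V_1=e_i+\sqrt y\,e_n$ and $V_2=\frac{\sqrt{-1}}2(e_i-\sqrt y\,e_n)$. The matrix in (\ref{sec}) is then $\xi=e_i\otimes\bar e_i-y\,e_n\otimes\bar e_n$, and $R(\xi)$ is a positive multiple of a sectional curvature. So
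$$R_{i\bar ii\bar i}-2yR_{i\bar in\bar n}+y^2R_{n\bar nn\bar n}\le0\qquad\text{for all }y>0.$$
Hence $R_{i\bar in\bar n}^2\le-R_{i\bar ii\bar i}\,S$. Now sum over $i$ and apply the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mai}]
Choose a prime $m>\max(n\Lambda,3)$, and let $\varphi$ be the profile of Key Lemma \ref{key}. Choose $L_0$ so that $U=U_0$ at distance at least $L_0$ from $H$. Take $\Gamma$ from Lemma \ref{lat} with $L=2L_0+1$, and let $X=\B/\Gamma$.

The closed tubes of radius $L_0$ about the mirrors are disjoint. Replace $\omega_0$ by $\omega_\varphi$ in each of them. Since $\omega_\varphi$ is invariant under the full stabilizer of $H$, the resulting form is well defined and $\Gamma$-invariant. By Lemma \ref{mod}(a) and Key Lemma \ref{key}, it defines a smooth K\"ahler metric $\omega_X$ on $X$ with very strongly negative curvature. The functions $\psi$ of Lemma \ref{mod}(c), extended by zero, descend to a smooth function on $X$. Hence $(n+1)\omega_X\in2\pi c_1(K_X)$. This proves (i).

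Let $\omega$ be any K\"ahler metric on $X$ with $K\le0$. There is a point of $D$ at which $Q>0$ and $nQ\ge mP$. Otherwise $nQ-mP$ would be nonpositive on $D$ and negative on the nonempty open set $\{Q>0\}$, contrary to Lemma \ref{obs}. At such a point, Lemma \ref{cs} gives $S\ge mQ/(n(n-1))$. By (\ref{ric}),
$$-\Ric_{n\bar n}\ge\frac{m+n(n-1)}{n(n-1)}\,Q\ge\frac{m+n}{n(n-1)}\,Q>0,$$
whereas for some $i<n$
$$0\le-\Ric_{i\bar i}\le\frac{P+Q}{n-1}\le\frac{m+n}{m(n-1)}\,Q.$$
Since $m/n>\Lambda$, we get $\Ric_{n\bar n}<\Lambda\Ric_{i\bar i}$. This proves (ii).

By (i) and \cite{aub}, \cite{yau}, $X$ has a unique K\"ahler metric with $\Ric(\omega)=-\omega$. By (ii) it cannot satisfy $K\le0$. If $n\ge3$, then $(n-2)m>n$ because $m>3$. So Lemma \ref{obs} gives a point with $R_{n\bar nn\bar n}>0$. This proves (iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{flow}]
Siu's theorem \cite{siu} says that a compact K\"ahler manifold homotopy equivalent to one of dimension at least two with very strongly negative curvature is biholomorphic or conjugate biholomorphic to it. So (a) follows from (i) and (ii). By Cao's theorem \cite{cao}, the flow $\partial_t\omega=-\Ric(\omega)-\omega$, started at any K\"ahler metric in $2\pi c_1(K_X)$, exists for all time and converges smoothly to the K\"ahler--Einstein metric. So (b) follows from (iii).
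\end{proof}

\section{Almost quarter-pinched K\"ahler metrics}
To prove Theorem \ref{pin} we use the cone angle $2\pi(m-1)/m$ in place of $2\pi/m$.

Fix a smooth function $\chi\ge0$ on $[1,\infty)$ which vanishes for $\tau\ge2$ and has $\chi(1)=0$, $\chi'(1)=1$. For $\mu>1$, the function
$$\varphi(\tau)=\tau(\tau-1)+(\mu-1)\chi(\tau)$$
is a profile of slope $\mu$ with $\tau_0=1$. The functions $a,b,c$ of Lemma \ref{mod} differ from their complex hyperbolic values $1,1,2$ by at most $C(\mu-1)$, where $C$ depends only on $\chi$. The matrix $\xi$ in (\ref{sec}) has rank at most two and $\tr\xi^2\le4$. Its block $A$ therefore satisfies $(\tr A)^2\le2\tr A^2\le8$. By (\ref{quad}), the sectional curvatures of $\omega_\varphi$ lie within $C'(\mu-1)$ of the interval $[-4,-1]$, where $C'$ is {\it independent of $n$}. Choose a prime $m\ge3$, depending only on $\varepsilon$, such that $\mu=m/(m-1)$ satisfies $C'(\mu-1)\le\varepsilon$.

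Take $\Gamma$ from Lemma \ref{lat}, with $L$ so large that the tubes in which $\omega_\varphi\neq\omega_0$ have disjoint closures, and insert $\omega_\varphi$ in these tubes as before. Give $\B/\Gamma$ the orbifold structure with isotropy ${\mathbb Z}/(m-1)$ along the images of the mirrors. Its uniformizing charts are $(z,W)$ with $W^{m-1}=w^m$, so that $W$ is a branch of $w^\mu$. By Lemma \ref{mod}(a), we obtain a compact K\"ahler orbifold $Y$ with $-4-\varepsilon\le K\le-1+\varepsilon$.

A complete Riemannian orbifold of nonpositive curvature is developable, by a theorem of Gromov \cite[Chapter III.$\mathcal G$, \S2]{bh}. Thus $Y=M/G$, where $M$ is a complete simply-connected K\"ahler manifold with the same curvature bounds, and $G$ is a discrete cocompact group of holomorphic isometries.

Lemma \ref{obs} applies to every orbifold K\"ahler metric on $Y$, with $\mu=m/(m-1)$. Indeed, $D$ is the same compact manifold as before. The $(m-1)$-st power of its orbifold normal bundle is its normal bundle in the manifold $\B/\Gamma$, so (\ref{chern}) holds with this $\mu$. The rest of that proof takes place in local charts or on $D$.

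Suppose that $M$ were biholomorphic to $\B$. Then $G$ would preserve the complex hyperbolic metric, which would descend to $Y$. This metric has $P=n(n-1)$ and $Q=n-1$. So $nQ-\mu P=n(n-1)(1-\mu)<0$, contradicting Lemma \ref{obs}.

Finally, a complete K\"ahler manifold whose holomorphic sectional curvature lies between two negative constants has a unique complete K\"ahler metric with $\Ric(\omega)=-\omega$ \cite{wy}. By uniqueness, this metric on $M$ is $G$-invariant and descends to $Y$. The inequality $(n-2)\mu>n$ is equivalent to $n>2m$. For such $n$, Lemma \ref{obs} gives a direction of positive holomorphic sectional curvature. This proves Theorem \ref{pin}. \qed

\begin{thebibliography}{99}

\bibitem{aub} T. Aubin, {\it \'Equations du type Monge--Amp\`ere sur les vari\'et\'es k\"ahl\'eriennes compactes}, Bull. Sci. Math. {\bf 102} (1978).

\bibitem{bla} J. Bland, {\it The Einstein--K\"ahler metric on $\{|z|^2+|w|^{2p}<1\}$}, Michigan Math. J. {\bf 33} (1986).

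\bibitem{bhc} A. Borel and Harish-Chandra, {\it Arithmetic subgroups of algebraic groups}, Ann. of Math. {\bf 75} (1962).

\bibitem{bh} M. Bridson and A. Haefliger, {\it Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{bg} K. Broder and H. Gaussier, {\it Curvature of hyperbolic complex manifolds}, arXiv:2606.05452.

\bibitem{cal} E. Calabi, {\it M\'etriques k\"ahl\'eriennes et fibr\'es holomorphes}, Ann. Sci. \'Ecole Norm. Sup. {\bf 12} (1979).

\bibitem{cao} H.-D. Cao, {\it Deformation of K\"ahler metrics to K\"ahler--Einstein metrics on compact K\"ahler manifolds}, Invent. Math. {\bf 81} (1985).

\bibitem{der} M. Deraux, {\it A negatively curved K\"ahler threefold not covered by the ball}, Invent. Math. {\bf 160} (2005).

\bibitem{ds} M. Deraux and H. Seshadri, {\it Almost quarter-pinched K\"ahler metrics and Chern numbers}, Proc. Amer. Math. Soc. {\bf 139} (2011).

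\bibitem{gt} M. Gromov and W. Thurston, {\it Pinching constants for hyperbolic manifolds}, Invent. Math. {\bf 89} (1987).

\bibitem{gh} H. Guenancia and U. Hamenst\"adt, {\it K\"ahler--Einstein metrics of negative curvature}, preprint, 2025.

\bibitem{hcw} Y. Hao, M. Chen and A. Wang, {\it On the negatively pinched properties of the disc bundles over negatively pinched K\"ahler manifolds}, arXiv:2509.04179.

\bibitem{hcwz} Y. Hao, M. Chen, A. Wang and B. Zhang, {\it The curvature estimation of the complete K\"ahler--Einstein metrics on the disk bundles}, arXiv:2609.14482.

\bibitem{her} L. Hern\'andez, {\it K\"ahler manifolds and $1/4$-pinching}, Duke Math. J. {\bf 62} (1991).

\bibitem{hs} A. Hwang and M. Singer, {\it A momentum construction for circle-invariant K\"ahler metrics}, Trans. Amer. Math. Soc. {\bf 354} (2002).

\bibitem{min} B. Minemyer, {\it K\"ahler manifolds with an almost $1/4$-pinched metric}, preprint, 2023.

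\bibitem{ms} G. D. Mostow and Y.-T. Siu, {\it A compact K\"ahler surface of negative curvature not covered by the ball}, Ann. of Math. {\bf 112} (1980).

\bibitem{oai} OpenAI, {\it A negatively pinched K\"ahler threefold without bounded holomorphic coordinates}, preprint, 2026, github.com/openai/math.

\bibitem{ses} H. Seshadri, {\it Negative sectional curvature and the product complex structure}, Math. Res. Lett. {\bf 13} (2006); arXiv:math/0602289.

\bibitem{sz} H. Seshadri and F. Zheng, {\it Complex product manifolds cannot be negatively curved}, Asian J. Math. {\bf 12} (2008).

\bibitem{siu} Y.-T. Siu, {\it The complex-analyticity of harmonic maps and the strong rigidity of compact K\"ahler manifolds}, Ann. of Math. {\bf 112} (1980).

\bibitem{st} M. Stover and D. Toledo, {\it Residual finiteness for central extensions of arithmetic lattices in $\mathrm{PU}(n,1)$}, Michigan Math. J. {\bf 72} (2022).

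\bibitem{wy} D. Wu and S.-T. Yau, {\it Invariant metrics on negatively pinched complete K\"ahler manifolds}, J. Amer. Math. Soc. {\bf 33} (2020).

\bibitem{yau} S.-T. Yau, {\it On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation, I}, Comm. Pure Appl. Math. {\bf 31} (1978).

\bibitem{yz} S.-T. Yau and F. Zheng, {\it Negatively $\frac14$-pinched Riemannian metric on a compact K\"ahler manifold}, Invent. Math. {\bf 103} (1991).

\bibitem{zhe} F. Zheng, {\it Examples of non-positively curved K\"ahler manifolds}, Comm. Anal. Geom. {\bf 4} (1996).

\end{thebibliography}

\end{document}
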